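\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\SR}{\mathcal{S}_{\R}}
\newcommand{\HR}{\mathrm{Homeo}_{\R}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Density of hyperbolicity for real entire functions]{On the density of hyperbolicity for real entire functions of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
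We consider real transcendental entire functions whose singular values are real and finite in number. Rempe-Gillen and van Strien proved that real-hyperbolic maps are dense in full families of such functions, provided that the functions have bounded criticality or satisfy a sector condition. They needed this assumption to exclude invariant line fields on the points that follow escaping singular orbits, as almost all points do for $e^z$ by a theorem of Rees and Lyubich.

We remove the assumption. No function in this class has an invariant line field on its Julia set, and real-hyperbolicity is dense in every full family. The new step holds for complex functions of finite type too, with no condition on growth, tracts or criticality. It combines the Rees--Lyubich pullback argument with an analysis of the rescaling limits of a line field.
\end{abstract}

\maketitle

\section{Introduction and main results}

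Whether hyperbolic maps are dense is one of the basic questions about a family of one-dimensional dynamical systems. It was answered positively for real quadratic polynomials by Graczyk and \'Swi\k{a}tek \cite{GS97} and Lyubich \cite{Lyu97}, and for real polynomials of any degree by Kozlovski, Shen and van Strien \cite{KSS07}.

Transcendental maps bring a new difficulty. A singular value may tend to infinity inside the Julia set, and its orbit may then govern a set of positive area. Rees \cite{Rees86} and Lyubich \cite{Lyu87} showed that almost every orbit of $e^z$ accumulates only on the orbit of $0$ and at infinity. Huang and Yao \cite{HY26} recently extended this to all compositions of maps $\lambda_ne^z$ with $\lambda_n$ in a compact subinterval of $(1/e,\infty)$, by making the pullback argument uniform in the sequence of maps. Here we apply a pullback argument to the density problem.

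Let $f$ be a transcendental entire function. We write $\J(f)$ for its Julia set, $\I(f)$ for the set of points whose orbits tend to infinity, and $S(f)$ for the closure of the set of finite critical and asymptotic values. The function is of \emph{finite type}, written $f\in\Sp$, if $S(f)$ is finite. Put
$$
\SR:=\{f\in\Sp: f(\R)\subset\R,\ S(f)\subset\R\}.
$$
Following \cite{RvS15}, we call $f\in\SR$ \emph{real-hyperbolic} if each singular value lies in the basin of an attracting cycle or in $\I(f)$. The second possibility must be allowed, because real escape persists under real perturbations, as for $\lambda e^z$ with $\lambda>1/e$. Let $\HR$ be the group of homeomorphisms of $\C$ that commute with complex conjugation and are increasing on $\R$. The real parameter space $M_f^{\R}$ of $f$ consists of all entire functions $\psi\circ f\circ\varphi^{-1}$ with $\varphi,\psi\in\HR$.

For a measurable function $\mu$ and a non-constant holomorphic map $h$, set
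$$
h^*\mu:=(\mu\circ h)\,\overline{h'}/h'.
$$
An \emph{invariant line field} of $f$ is a measurable function $\mu$ on $\C$ with $|\mu|\in\{0,1\}$, which vanishes outside $\J(f)$, is non-zero on a set of positive area, and satisfies $f^*\mu=\mu$ almost everywhere. We study two questions.
\begin{enumerate}[(I)]
\item \emph{Is real-hyperbolicity dense in every full family in $\SR$}?
\item \emph{Can an invariant line field live on the points that follow escaping singular orbits}?
\end{enumerate}

The strongest earlier answer to the first question that we know is due to Rempe-Gillen and van Strien. A function has \emph{bounded criticality} if it has no finite asymptotic values and the degrees of its critical points are bounded. It satisfies the \emph{sector condition} if, for each $M>0$ and each real half-axis along which some real orbit accumulates at infinity, $|f|>M$ in a truncated sector around that half-axis.

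\begin{mainthm}[\cite{RvS15}, Theorem 1.6]\label{thm-A}
Let $(f_\lambda)_{\lambda\in N}$ be a continuous family in $\SR$, where $N$ is a manifold of dimension $n\geq1$. Assume that
\begin{enumerate}[(a)]
\item each $f_\lambda$ has at most $n$ singular values;
\item no two members of the family are conjugate by a real affine map;
\item all $f_\lambda$ have bounded criticality, or all $f_\lambda$ satisfy the sector condition.
\end{enumerate}
Then the real-hyperbolic parameters are dense in $N$.
\end{mainthm}

Conditions (a) and (b) say that the family is full, that is, it has one parameter for each singular value. Condition (c) restricts the geometry of the functions, and the general case was left open in \cite{RvS15}. Later approximation results in complex parameter spaces, such as \cite{AC22a,AC22b}, assume that the singular orbits are non-recurrent. Our first theorem answers Question (I).

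\begin{theorem}\label{thm-density}
For every $f\in\SR$ there are $\varphi,\psi\in\HR$, arbitrarily close to the identity, such that $\psi\circ f\circ\varphi^{-1}$ is entire and real-hyperbolic. Moreover, Theorem \ref{thm-A} holds without condition \textup{(c)}.
\end{theorem}

We turn to the second question. For $f\in\Sp$, let $P(f)$ be the closure of the union of the orbits of all singular values. Let $P_B(f)$ be the closure of the union of those singular orbits that are bounded. It is compact and forward invariant. Condition (c) enters the proof of Theorem \ref{thm-A} only through Question (II). The other parts of that proof apply to the whole class $\SR$, and we use them in the following form.

\begin{mainthm}[\cite{RvS15}]\label{thm-B}
Let $f\in\SR$.
\begin{enumerate}[(i)]
\item Every invariant line field of $f$ vanishes almost everywhere on the set of points $z$ with $\dist(f^n(z),P_B(f))\to0$.
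\item If no map in $M_f^{\R}$ has an invariant line field, then $\psi\circ f\circ\varphi^{-1}$ is entire and real-hyperbolic for suitable $\varphi,\psi\in\HR$ arbitrarily close to the identity. In Theorem \ref{thm-A}, condition \textup{(c)} may be replaced by this hypothesis on each $f_\lambda$.
\item If $g\in\SR$ is conjugate to $f$ by an element of $\HR$, then $f$ and $g$ are quasiconformally conjugate.
\end{enumerate}
\end{mainthm}

The escaping points were treated by Rempe.

\begin{mainthm}[\cite{Rem09}]\label{thm-C}
If $S(f)$ is bounded, then every invariant line field of $f$ vanishes almost everywhere on $\I(f)$.
\end{mainthm}

What remains are the orbits of Rees--Lyubich type, which are unbounded and do not escape. Line fields on them were excluded for $e^z$ in \cite{GGS85,Lyu87}, and under bounded criticality or the sector condition in \cite{RvS11,RvS15}. Our second theorem needs neither condition, and the function need not be real.

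\begin{theorem}\label{thm-main}
Let $f\in\Sp$, and suppose that the orbit of each singular value is bounded or tends to infinity. If $\mu$ is an invariant line field of $f$, then $P_B(f)\neq\emptyset$ and
$$
\dist(f^n(z),P_B(f))\to0
$$
for almost every $z$ with $\mu(z)\neq0$. In particular, the points with unbounded orbit carry no invariant line field.
\end{theorem}

The proof of Theorem \ref{thm-main} does not use Theorems \ref{thm-A} and \ref{thm-B}. For real functions it has the following consequence.

\begin{corollary}\label{cor-main}
No function $f\in\SR$ has an invariant line field. If $\J(f)=\C$ and $g\in\SR$ is conjugate to $f$ by an element of $\HR$, then $f$ and $g$ are affinely conjugate.
\end{corollary}

\begin{proof}
By Lemma \ref{lem-real} in the appendix, Theorem \ref{thm-main} applies to $f$. Together with Theorem \ref{thm-B}(i), it gives the first claim. For the second, let $\beta$ be the Beltrami coefficient of the quasiconformal conjugacy given by Theorem \ref{thm-B}(iii). Then $f^*\beta=\beta$. If $\beta$ were non-zero on a set of positive area, then $\beta/|\beta|$, extended by zero, would be an invariant line field. Hence the conjugacy is conformal, and so affine.
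\end{proof}

Theorem \ref{thm-density} follows from Corollary \ref{cor-main} and Theorem \ref{thm-B}(ii), since $M_f^{\R}\subset\SR$.

\begin{remark}
Condition (c) fails already for elementary families. For example,
$$
f_{a,b,c}(z)=a+b\exp(c\cosh z),\qquad a\in\R,\ b,c>0,
$$
is a full family of unimodal maps, with singular values $a$ and $a+be^{\pm c}$. The function tends to $a$ at both ends of the line $\Im z=\pi$. So it has an asymptotic value and does not satisfy the sector condition.
\end{remark}

We take the scheme of the proof from Rees and Lyubich; similar steps appear in the work of Huang and Yao. Inverse branches compare a density point with the later part of its orbit (cf.\ \cite[Section 4]{HY26}). A small neighbourhood of the singular value is then carried along its escaping orbit, with controlled distortion, up to a stopping time defined by the derivative (cf.\ \cite[Lemma 6.2]{HY26}). The idea that a line field must look radial near the singular value, and that this picture can be moved along the singular orbit, is already used in \cite{RvS15} under the sector condition. Blowing up line fields is a standard method \cite{McM94}, and related annular limit models for exponential maps appear in \cite{HSS09}.

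The new ingredient is Theorem \ref{thm-key}, which deals with the step after the stopping time. As in the non-autonomous setting, one meets a different map at each such time, namely a different rescaling of $f$. These rescalings need not form a normal family. In place of explicit estimates we use the deck transformations of $f$ over discs around \emph{all} of its singular values.

\textbf{Structure of the article.} Section \ref{sec:fields} recalls why an invariant line field is nowhere flat. Section \ref{sec:covering} collects covering properties. In Section \ref{sec:orbit} we state Theorem \ref{thm-key} and deduce Theorem \ref{thm-main} from it by the pullback argument. Section \ref{sec:cells} describes the preimages of discs around singular values, and Section \ref{sec:key} proves Theorem \ref{thm-key}. The appendix contains an elementary fact about real orbits.

\textbf{Some notations.} We write $D(z,r)$ for an open disc, $\Delta=D(0,1)$, and $\mathbb L$ for the left half-plane. For positive sequences, $s_k\asymp t_k$ means that $s_k/t_k$ and $t_k/s_k$ are bounded. Holomorphic maps converge locally uniformly, and line fields converge in $L^1_{\rm loc}$. For $q\in\C$ and $s>0$ put
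$$
\mu_{q,s}(\zeta):=\mu(q+s\zeta).
$$
A \emph{model field} is either a constant $c$ or a \emph{cylindrical field} $\kappa(\zeta)=c\,\zeta/\overline\zeta$, where $|c|=1$. Locally $\kappa=\log^*c$. The field $\kappa$ is preserved by pullback under every map $a\zeta^d$ with $a\ne0$ and $d\geq1$. The origin is the only point near which it has no continuous representative.

\section{Line fields for transcendental entire functions}\label{sec:fields}

From now until the appendix, $f\in\Sp$ and $\mu$ is an invariant line field of $f$. The following continuity property will be used repeatedly.

\begin{lemma}\label{lem-cont}
Let $|\nu_k|\leq1$ and $\nu_k\to\nu$ on a domain $V$. If holomorphic maps $h_k$ converge on a domain $U$ to a non-constant map $h:U\to V$, then $h_k^*\nu_k\to h^*\nu$ on $U$.
\end{lemma}

\begin{proof}
The fields are bounded and the critical points of $h$ are isolated. So it suffices to work on a small disc on which $h$ and $h_k$, for large $k$, are uniformly bi-Lipschitz. There $(\nu_k-\nu)\circ h_k\to0$ in $L^1$ by a change of variables. Approximating $\nu$ in $L^1$ by continuous functions gives $\nu\circ h_k\to\nu\circ h$. Finally, $h_k'\to h'$.
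\end{proof}

We say that $\mu$ is \emph{flat} on a disc if $\mu=\overline{h'}/h'$ almost everywhere on it, for some univalent $h$. The next result is known \cite{GKS04,MR12}; we include the short proof.

\begin{theorem}\label{thm-flat}
The field $\mu$ is not flat on any disc.
\end{theorem}

\begin{proof}
Such a disc would lie in $\J(f)$, and so would contain a repelling periodic point $z_0$ \cite{Bak68}. Let $n$ be its period and $\lambda$ its multiplier. Let $L$ be the entire linearizing map, so that
$$
L(0)=z_0,\qquad L'(0)=1,\qquad f^n(L(\zeta))=L(\lambda\zeta).
$$
The field $\nu=L^*\mu$ satisfies $\nu(\zeta)=\nu(\lambda\zeta)\overline\lambda/\lambda$, and near $0$ it is continuous and of modulus one. Letting $\zeta\to0$ shows that $\lambda$ is real. Then $\nu(\zeta)=\nu(\lambda^{-j}\zeta)$ for all $j$, so $\nu$ is a non-zero constant.

Suppose that $L(\zeta_1)=L(\zeta_2)=w$, where $w$ is not one of the countably many critical values of $L$. The local map $\gamma$ with $L\circ\gamma=L$ and $\gamma(\zeta_1)=\zeta_2$ preserves $\nu$. Its derivative is therefore real, and $\gamma(\zeta)=a\zeta+b$ with $a\in\R$. The identity $L\circ\gamma=L$ now holds in $\C$. We have $a=\pm1$, since otherwise $\gamma$ or $\gamma^{-1}$ is a contraction and $L$ is constant. Hence $L^{-1}(w)$ consists of at most two cosets of the discrete group $\Gamma$ of periods of $L$.

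The functional equation gives $\lambda\Gamma\subset\Gamma$, and the index is finite because the ranks agree. So $(f^n\circ L)^{-1}(w)=\lambda^{-1}L^{-1}(w)$ consists of finitely many cosets of $\Gamma$. As $L$ omits at most one value, $w$ has finitely many preimages under $f^n$. This holds for uncountably many $w$, contrary to Picard's theorem.
\end{proof}

\begin{corollary}\label{cor-flat}
Suppose that $\mu_{q_k,s_k}$ converges to a model field. Let $g_k,F_k$ be holomorphic on a domain $U$, with $F_k^*\mu=g_k^*\mu_{q_k,s_k}$. Then $(g_k)$ and $(F_k)$ cannot both converge to non-constant holomorphic functions.
\end{corollary}

\begin{proof}
Otherwise the limits $\nu$, $g$ and $F$ satisfy $F^*\mu=g^*\nu$ by Lemma \ref{lem-cont}. If $F'$, $g'$ and $g$ are non-zero at $\zeta$, then $\mu$ is flat near $F(\zeta)$.
\end{proof}

\section{Covering properties of functions of finite type}\label{sec:covering}

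Let $G$ be a transcendental entire function. Let $D$ be a round disc in $\hat\C$ with centre $v$ such that $D\setminus\{v\}\subset\C\setminus S(G)$, and let $\pi:D\to\Delta$ be a M\"obius map with $\pi(v)=0$. By the classification of coverings of the punctured disc, each component $T$ of $G^{-1}(D)$ is simply connected, and on $T$ one has
\begin{equation}\label{eq-normal}
\pi\circ G=M^d\quad\text{or}\quad \pi\circ G=e^{M}.
\end{equation}
Here $M$ maps $T$ conformally onto $\Delta$ in the first case and onto $\mathbb L$ in the second, and $M^d$ is a power. The \emph{degree} of $T$ is $d$ or $\infty$ respectively. If $v=\infty$, the degree is infinite. If $v\in\C\setminus S(G)$, it is $1$.

When such maps degenerate, their deck groups become continuous.

\begin{lemma}\label{lem-deck}
Let $\Phi_k=M_k^{d_k}$ or $\Phi_k=e^{M_k}$, where $M_k$ maps $\Delta$ conformally onto $\Delta$ or $\mathbb L$ respectively. Suppose that $\Phi_k\to0$. Then, along a subsequence, there is a non-trivial elliptic or parabolic one-parameter subgroup of $\mathrm{Aut}(\Delta)$, each element of which is a limit of automorphisms $\gamma_k$ with $\Phi_k\circ\gamma_k=\Phi_k$. The subgroup is parabolic if $\Phi_k=e^{M_k}$ for all $k$.
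\end{lemma}

\begin{proof}
Consider the vector field $V_k=i\Phi_k/\Phi_k'$. In the coordinate $M_k$ it generates the rotations of $\Delta$ or the vertical translations of $\mathbb L$. So it is a non-zero element of the three-dimensional Lie algebra of $\mathrm{Aut}(\Delta)$, and its flow at the times $2\pi j$, $j\in\Z$, preserves $\Phi_k$. In the two cases its hyperbolic length is
$$
\frac{2|M_k|}{d_k(1-|M_k|^2)}=\frac1{d_k\sinh\log(1/|M_k|)}
\qquad\text{and}\qquad\frac1{|\Re M_k|}.
$$
Both are at most $1/\log(1/|\Phi_k|)$. Thus $V_k\to0$ pointwise, and hence in any norm on the Lie algebra.

Pass to a subsequence with $V_k/\|V_k\|\to V$. Given $t\in\R$, choose integers $j_k$ with $2\pi j_k\|V_k\|\to t$. The flow of $V_k$ at time $2\pi j_k$ converges to the flow of $V$ at time $t$. The type of the limit group follows because the conditions $\mathrm{trace}^2\leq4$ and $\mathrm{trace}^2=4$ are closed.
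\end{proof}

\begin{lemma}\label{lem-half}
Let $g$ be univalent on $\Delta$ and $|c|=1$. If $g^*c$ is preserved by a non-trivial elliptic or parabolic one-parameter subgroup of $\mathrm{Aut}(\Delta)$, then $g(\Delta)$ is a half-plane.
\end{lemma}

\begin{proof}
Conjugating by $g$ gives a group of automorphisms of $T=g(\Delta)$ with real derivative. They have the form $a_t\zeta+b_t$, where $a_t>0$ by continuity. So the group consists of the dilations about one point or of the translations in one direction. Since $T$ is simply connected and $T\neq\C$, it is a sector in the first case, and a strip or a half-plane in the second. Dilations of a sector and translations of a strip are hyperbolic automorphisms, which leaves the half-plane.
\end{proof}

We also need the expansion estimate of Eremenko and Lyubich \cite[Lemma 1]{EL92}. If $S(f)\cup\{f(0)\}\subset D(0,R)$, then
\begin{equation}\label{eq-EL}
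\left|\frac{zf'(z)}{f(z)}\right|\geq\frac1{4\pi}\log\frac{|f(z)|}{R}\qquad\text{whenever }|f(z)|>R.
\end{equation}
Finally, the theorems of Koebe and Hurwitz will be used in the following forms.
\begin{enumerate}
\item[(K1)] If $h$ is univalent on $\Delta$ and $r=\dist(h(0),\partial h(\Delta))$, then $r\leq|h'(0)|\leq4r$.
\item[(K2)] Let $h_k$ be univalent on a domain $B$ and $a_k\to a\in B$. If $h_k(a_k)$ is bounded and $|h_k'(a_k)|\asymp1$, then a subsequence converges to a univalent map $h$. Along it, each compact subset of $h(B)$ eventually lies in $h_k(B)$.
\item[(K3)] If $h_k$ is univalent on $D(0,R_k)$, where $R_k\to\infty$, and $h_k(0)=0$, $|h_k'(0)|=1$, then a subsequence converges on $\C$ to a rotation.
\end{enumerate}

\section{A typical trajectory in the support of a line field}\label{sec:orbit}

Theorem \ref{thm-main} rests on the following statement, which is proved in Section \ref{sec:key}.

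\begin{theorem}\label{thm-key}
Let $q_k\in\C$ and $s_k>0$ satisfy
\begin{equation}\label{eq-key}
f(q_k)\to\infty\qquad\text{and}\qquad s_k\left|\frac{f'(q_k)}{f(q_k)}\right|\to\infty.
\end{equation}
Then $\mu_{q_k,s_k}$ does not converge to a cylindrical field.
\end{theorem}

Call $p\in\C$ a \emph{cylindrical point} if $\mu_{p,r_k}$ converges to a cylindrical field for some sequence $r_k\to0$. We first produce such points by pulling back to a Lebesgue point.

\begin{proposition}\label{pro-pullback}
Let $z$ be a Lebesgue point of $\mu$ with $\mu(z)\neq0$ which is not preperiodic. Suppose that the orbit of $z$ accumulates at $p\in\C$, and that $p$ is not an accumulation point of $P(f)$. Then $p\in P(f)$, and $p$ is a cylindrical point.
\end{proposition}

\begin{proof}
Choose $D=D(p,\delta)$ with $D\cap P(f)\subset\{p\}$. Choose $n_k\to\infty$ such that $u_k:=f^{n_k}(z)-p$ tends to $0$ and $0<|u_k|<\delta$. Let $U_k$ be the component of $f^{-n_k}(D)$ containing $z$. Since $S(f^{n_k})\subset P(f)$, the normal form \eqref{eq-normal} applies to $U_k$; let $d_k$ be the degree. We have
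\begin{equation}\label{eq-shrink}
\dist(z,\partial U_k)\to0.
\end{equation}
Indeed, otherwise infinitely many iterates would be uniformly bounded on a fixed disc around $z\in\J(f)$, and this disc contains a repelling periodic point.

Suppose that $d_k=d<\infty$ along a subsequence. Let $g_k:\Delta\to U_k$ be conformal with $g_k(0)=z$, and put $s_k=|g_k'(0)|$. By \eqref{eq-shrink} and (K1), $s_k\to0$, so $\mu_{z,s_k}$ tends to the constant $\mu(z)$. Also
$$
f^{n_k}\circ g_k=p+\delta M_k^d,\qquad M_k\in\mathrm{Aut}(\Delta),\quad M_k(0)\to0.
$$
Along a further subsequence, both these maps and the maps $(g_k-z)/s_k$ have non-constant limits. This contradicts Corollary \ref{cor-flat}. Thus $d_k\to\infty$, where the value $\infty$ is allowed. In particular $p\in P(f)$.

On the half-plane $\Re\zeta<\log(\delta/|u_k|)$, define $h_k$ with values in $U_k$ by
$$
f^{n_k}(h_k(\zeta))=p+u_ke^\zeta,\qquad h_k(0)=z.
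$$
In the coordinate $M$ of \eqref{eq-normal}, this map is $M(z)e^{\zeta/d_k}$ or $M(z)+\zeta$. So $h_k$ is univalent on $D(0,R_k)$, where
$$
R_k=\min\{\pi d_k,\ \log(\delta/|u_k|)\}\to\infty.
$$
By \eqref{eq-shrink} and (K1), $h_k'(0)\to0$. By (K3) we may assume that $(h_k-z)/|h_k'(0)|$ tends to a rotation. Since $z$ is a Lebesgue point, Lemma \ref{lem-cont} shows that $h_k^*\mu$ tends on $\C$ to a constant $c$ of modulus one.

Put $r_k=|u_k|$, and assume that $u_k/r_k$ converges. By invariance, $h_k^*\mu$ is the pullback of $\mu_{p,r_k}$ under $\zeta\mapsto(u_k/r_k)e^\zeta$. Apply Lemma \ref{lem-cont} to the local inverses of these maps. We obtain $\mu_{p,r_k}\to\log^*c$ on $\C\setminus\{0\}$, and hence on $\C$, because the fields are bounded.
\end{proof}

Next we carry this picture along an escaping orbit.

\begin{proposition}\label{pro-transport}
If some $p\in\I(f)$ is a cylindrical point, then there are $q_k$ and $s_k$ satisfying \eqref{eq-key} such that $\mu_{q_k,s_k}$ converges to a cylindrical field.
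\end{proposition}

\begin{proof}
Let $\mu_{p,r_k}\to\kappa$. Write $f(p+u)=f(p)+au^d+\cdots$ with $a\neq0$. The maps
$$
\zeta\mapsto\frac{f(p+r_k\zeta)-f(p)}{|a|r_k^d}
$$
converge to $(a/|a|)\zeta^d$. Lemma \ref{lem-cont}, applied to their local inverses, shows that $f(p)$ is also a cylindrical point. So we may replace $p$ by any of its iterates.

By \eqref{eq-EL} there is $R_1>R$ such that $|zf'(z)/f(z)|\geq4$ whenever $|f(z)|\geq R_1$. We assume that the points $p_m=f^m(p)$ satisfy $|p_m|\geq2R_1$ for all $m\geq0$. Put $B_m=D(p_m,|p_m|/2)$. The branch $\psi$ of $f^{-1}$ on $B_{m+1}$ with $\psi(p_{m+1})=p_m$ omits $0$ and satisfies
$$
\left|\frac{\psi'(w)}{\psi(w)}\right|\leq\frac1{4|w|}\leq\frac1{2|p_{m+1}|}.
$$
Hence $|\psi/p_m-1|\leq e^{1/4}-1<1/2$, that is, $\psi(B_{m+1})\subset B_m$. Composing these branches gives a univalent branch $\psi_m$ of $f^{-m}$ on $B_m$ with $\psi_m(p_m)=p$.

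We now choose the stopping time. Put $\Lambda_m=|(f^m)'(p)|/|p_m|$. This sequence is increasing, and by \eqref{eq-EL},
\begin{equation}\label{eq-gaps}
\frac{\Lambda_{m+1}}{\Lambda_m}=\left|\frac{p_mf'(p_m)}{f(p_m)}\right|\to\infty.
\end{equation}
Let $\epsilon_k=\|\mu_{p,r_k}-\kappa\|_{L^1(\Delta)}$, and choose $L_k\to\infty$ with $L_k^4\epsilon_k\to0$. Since $\kappa$ is invariant under dilations, every $r\in[r_k/L_k^2,r_k/L_k]$ satisfies
$$
\|\mu_{p,r}-\kappa\|_{L^1(D(0,L_k))}\leq L_k^4\epsilon_k.
$$
The corresponding values of $\log(1/r)$ fill an interval whose length and left endpoint tend to infinity. By \eqref{eq-gaps}, we can choose one of them whose distance from the set $\{\log\Lambda_m:m\geq0\}$ tends to infinity with $k$. This gives radii $r_k'$ and times $m=m_k\to\infty$ with
$$
\mu_{p,r_k'}\to\kappa,\qquad r_k'\Lambda_{m}\to0,\qquad r_k'\Lambda_{m+1}\to\infty.
$$

Set $q_k=p_m$ and $s_k=r_k'|(f^m)'(p)|$. Then $f(q_k)\to\infty$ and $s_k|f'(q_k)/f(q_k)|=r_k'\Lambda_{m+1}$, so \eqref{eq-key} holds. The map
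$$
h_k(\zeta)=\frac{\psi_m(q_k+s_k\zeta)-p}{r_k'}
$$
is univalent for $|\zeta|<1/(2r_k'\Lambda_m)$, with $h_k(0)=0$ and $|h_k'(0)|=1$. By (K3), a subsequence tends to a rotation. Along it, $\mu_{q_k,s_k}=h_k^*\mu_{p,r_k'}\to\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}, assuming Theorem \ref{thm-key}]
Let $P_I$ be the union of the escaping singular orbits. It has no finite accumulation point, and $P(f)=P_B(f)\cup P_I$. By Theorem \ref{thm-C}, almost every $z$ with $\mu(z)\neq0$ is a Lebesgue point that is neither escaping nor preperiodic. Fix such a point $z$. Its orbit has at least one finite limit point.

Suppose that a finite limit point $p$ lies outside $P_B(f)$. Then $p$ is not an accumulation point of $P(f)$. By Proposition \ref{pro-pullback}, $p$ is a cylindrical point and belongs to $P_I\subset\I(f)$. Proposition \ref{pro-transport} and Theorem \ref{thm-key} show that this is impossible. So all finite limit points lie in $P_B(f)$, which is therefore not empty.

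Choose $R_2$ with $P_B(f)\subset D(0,R_2)$. The orbit of $z$ visits this disc infinitely often. If it also left the disc infinitely often, there would be a finite limit point $w$ with $|f(w)|\geq R_2$. But $w\in P_B(f)$, and $P_B(f)$ is forward invariant. Hence the orbit is bounded, and its distance to $P_B(f)$ tends to zero.
\end{proof}

\section{Geometry of the preimages of singular discs}\label{sec:cells}

Put $\hat S=S(f)\cup\{\infty\}$. Fix round discs $D_v\subset\hat\C$ centred at the points $v\in\hat S$, with pairwise disjoint closures. Fix M\"obius maps $\pi_v:D_v\to\Delta$ with $\pi_v(v)=0$. Let $\mathcal D$ be the union of these discs. We call the components of $f^{-1}(\mathcal D)$ \emph{cells}; they are described by \eqref{eq-normal}. Define
$$
\rho(z):=\dist\bigl(z,\C\setminus f^{-1}(\mathcal D)\bigr).
$$
This function is finite and $1$-Lipschitz. In a cell it equals the distance to the boundary of that cell, and outside the cells it is zero.

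\subsection{Estimates over a regular value}

\begin{lemma}\label{lem-regular}
Suppose that $f(w_k)\to a\in\C\setminus S(f)$, and put $t_k=1/|f'(w_k)|$. There is $C>1$ with the following properties.
\begin{enumerate}[(a)]
\item For large $k$ we have $\rho(w_k)\leq Ct_k$, and $\rho\geq t_k/C$ at some point of $D(w_k,Ct_k)$.
\item If $f(q_k)$ tends to a point of $\hat S$, then $t_k\leq C|w_k-q_k|$ for large $k$.
\item If $s_k\asymp t_k$ and $|w_k-q_k|=O(s_k)$, then $\mu_{q_k,s_k}$ does not converge to a model field.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a bounded simply connected domain $B$, with $\overline B\cap S(f)=\emptyset$, that contains $a$ and a point $b\in\partial\mathcal D$. It also contains a closed disc $B'\subset\mathcal D$. Let $\phi_k$ be the branch of $f^{-1}$ on $B$ with $\phi_k(f(w_k))=w_k$. By (K2), the maps $(\phi_k-w_k)/t_k$ form a precompact sequence, all of whose limits are univalent.

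It follows that $\phi_k(b)$, which lies in no cell, is at distance $O(t_k)$ from $w_k$. Likewise $\phi_k(B')$, which lies in a cell, is within distance $O(t_k)$ of $w_k$ and contains a disc of radius comparable to $t_k$. This proves (a). The set $\phi_k(B)$ contains a disc around $w_k$ of radius comparable to $t_k$. In (b) it omits $q_k$ for large $k$, which gives the claim. For (c), pass to a subsequence and apply Corollary \ref{cor-flat} on $B$, with $g_k=(\phi_k-q_k)/s_k$ and $F_k=\mathrm{id}$.
\end{proof}

\subsection{The shape of a cell of definite size}

\begin{proposition}\label{pro-cell}
Suppose that $\mu_{q_k,s_k}$ converges to a model field $\nu$ and that $f(q_k)\to v_0\in\hat S$. If $\nu$ is cylindrical, suppose also that $v_0=\infty$. Let $w_k=q_k+s_k\zeta_k$, where
$$
\zeta_k\to\zeta_0\in\C\qquad\text{and}\qquad\rho(w_k)\asymp s_k,
$$
and let $T_k$ be the cell containing $w_k$. Then $\nu$ is constant. Moreover, along a subsequence, there is an open half-plane containing $\zeta_0$, each compact subset of which eventually lies in $(T_k-q_k)/s_k$.
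\end{proposition}

\begin{proof}
We may assume that $f(w_k)\to v\in\hat\C$. If $v\notin\hat S$, then parts (a) and (b) of Lemma \ref{lem-regular} give $t_k\asymp s_k$, which contradicts part (c). So $v\in\hat S$, and $T_k$ is a component of $f^{-1}(D_v)$ for large $k$.

Let $g_k:\Delta\to(T_k-q_k)/s_k$ be conformal with $g_k(0)=\zeta_k$. By (K1) and (K2), we may assume that $g_k$ converges to a univalent map $g$. Each compact subset of $T=g(\Delta)$ then eventually lies in $(T_k-q_k)/s_k$. Put $F_k=f(q_k+s_kg_k)$. We have
\begin{equation}\label{eq-limit}
F_k^*\mu=g_k^*\mu_{q_k,s_k}\to g^*\nu.
\end{equation}
The maps $\Phi_k=\pi_v\circ F_k$ send $\Delta$ into itself, and $\Phi_k(0)\to0$. By Corollary \ref{cor-flat}, no subsequence has a non-constant limit. (If $v=\infty$, such a limit would have no zeros by Hurwitz's theorem, so the limit of $F_k$ would be holomorphic in this case too.) Hence $\Phi_k\to0$, and Lemma \ref{lem-deck} provides an elliptic or parabolic one-parameter group. An automorphism that preserves $\Phi_k$ preserves $F_k^*\mu$. So by \eqref{eq-limit} and Lemma \ref{lem-cont}, the group preserves $g^*\nu$.

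If $\nu$ is constant, then $T$ is a half-plane by Lemma \ref{lem-half}, as required. It remains to exclude $\nu=c\,\zeta/\overline\zeta$.

\noindent\textbf{Case 1:} $0\notin T$. Then $\log g$ is univalent on $\Delta$, and $g^*\nu=(\log g)^*c$. By Lemma \ref{lem-half}, the image of $\log g$ is a half-plane. A half-plane contains two points that differ by $2\pi i$, which contradicts the injectivity of $g$.

\noindent\textbf{Case 2:} $0\in T$. Then $q_k\in T_k$ for large $k$, so $v=v_0=\infty$. The cells $T_k$ have infinite degree, and the group is parabolic. However, it must fix $g^{-1}(0)$, the only point of $\Delta$ near which $g^*\nu$ has no continuous representative. This is again a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm-key}}\label{sec:key}

Suppose that \eqref{eq-key} holds and that $\mu_{q_k,s_k}$ converges to a cylindrical field $\kappa$. The functions
$$
\rho_k(\zeta):=\rho(q_k+s_k\zeta)/s_k
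$$
are non-negative and $1$-Lipschitz. After passing to a subsequence, they converge locally uniformly, either to $+\infty$ or to a finite function. We obtain a contradiction in each of three cases.

\medskip
\noindent\textbf{Case 1:} $\rho_k\to+\infty$.

For large $k$, the point $q_k$ lies in a cell over $D_\infty$. By \eqref{eq-normal}, a branch $\tau_k$ of $\log f$ is univalent on this cell. Put $\sigma_k=s_k\tau_k'(q_k)$, so that $|\sigma_k|\to\infty$ by \eqref{eq-key}. By (K1), the map
$$
h_k(\zeta)=\frac{\tau_k^{-1}(\tau_k(q_k)+\sigma_k\zeta)-q_k}{s_k}
$$
is defined and univalent for $|\zeta|<\rho_k(0)/4$. Since $h_k(0)=0$ and $h_k'(0)=1$, it tends to the identity, and so $h_k^*\mu_{q_k,s_k}\to\kappa$.

By invariance, $h_k^*\mu_{q_k,s_k}$ is the pullback of $\mu$ under $\zeta\mapsto f(q_k)e^{\sigma_k\zeta}$. It therefore has the period $2\pi i/\sigma_k$, which tends to zero. Along a subsequence, suitable integer multiples of these periods converge to a number of modulus one. This number is a period of $\kappa$, which is impossible because $\kappa$ has exactly one singular point.

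\medskip
\noindent\textbf{Case 2:} the limit of $\rho_k$ is finite, and positive at some point $\zeta_0$.

Proposition \ref{pro-cell}, applied with $w_k=q_k+s_k\zeta_0$, says that $\kappa$ is constant, which is false.

\medskip
\noindent\textbf{Case 3:} $\rho_k\to0$.

Here the cells are thin at the scale $s_k$. We shall find a smaller scale at which one of them looks like a half-plane, and show that this prevents them from becoming thin.

We first choose a point at which $\mu$ is almost constant on all smaller scales. Let $e_k$ equal $|\mu_{q_k,s_k}-\kappa|$ on $D(0,3)$ and zero elsewhere, so that $\|e_k\|_{L^1}\to0$. By the weak type $(1,1)$ inequality, there are points $\xi_k$ with $1\leq|\xi_k|\leq2$ at which the Hardy--Littlewood maximal function of $e_k$ tends to zero. We may assume that $\xi_k\to\xi_0$. Put $x_k=q_k+s_k\xi_k$. As $\kappa$ is continuous at $\xi_0$, we have
\begin{equation}\label{eq-good}
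\mu_{x_k,t_k}\to\kappa(\xi_0)\qquad\text{for every positive sequence }t_k=o(s_k).
\end{equation}

We may also assume that $f(x_k)\to v_0\in\hat\C$, and we claim that $v_0\in\hat S$. If not, apply Lemma \ref{lem-regular} with $w_k=x_k$ and $t_k=1/|f'(x_k)|$. Since $f(q_k)\to\infty$, part (b) gives $t_k=O(s_k)$. Since $\rho_k\to0$, the second statement in part (a) then gives $t_k=o(s_k)$. Now \eqref{eq-good} contradicts part (c), applied with centres $x_k$ and radii $t_k$. This proves the claim. In particular, $\rho(x_k)>0$ for large $k$.

Consider the continuous non-decreasing function
$$
m_k(t):=\max\{\rho(w):|w-x_k|\leq t\}.
$$
We have $m_k(0)>0$ and $m_k(s_k)=o(s_k)$. For large $k$, let $t_k$ now denote the largest $t\in(0,s_k]$ with $m_k(t)\geq t/2$. Then
$$
m_k(t_k)=t_k/2,\qquad t_k\leq2m_k(s_k)=o(s_k).
$$
Choose $w_k=x_k+t_k\zeta_k$ with $|\zeta_k|\leq1$ and $\rho(w_k)=t_k/2$, and assume that $\zeta_k\to\zeta_0$. By \eqref{eq-good} and the claim, Proposition \ref{pro-cell} applies with $(x_k,t_k)$ in place of $(q_k,s_k)$.

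Let $H\ni\zeta_0$ be the resulting half-plane, and let $\eta$ be its inward unit normal. The closed disc of radius $3$ around $\zeta_0+3\eta$ lies in $H$. Along a subsequence we therefore have
$$
\rho\bigl(x_k+t_k(\zeta_0+3\eta)\bigr)\geq3t_k.
$$
Since $|\zeta_0+3\eta|\leq4$, this gives $m_k(4t_k)\geq3t_k>4t_k/2$. But $4t_k\leq s_k$ for large $k$, which contradicts the maximality of $t_k$. This completes the proof of Theorem \ref{thm-key}. \qed

\section{Appendix}

The following well-known fact was used in Corollary \ref{cor-main}.

\begin{lemma}\label{lem-real}
If $f\in\SR$, then every real orbit is bounded or tends to infinity.
\end{lemma}

\begin{proof}
By \eqref{eq-EL}, there is $R_1$ such that $|xf'(x)/f(x)|\geq2$ whenever $|f(x)|\geq R_1$. Suppose that $f$ is unbounded on $[0,\infty)$. Then at some $x_0>0$ we have $|f(x_0)|>R_1$ and $(\log|f|)'(x_0)>0$. This derivative cannot vanish while $|f|\geq R_1$, so $(\log|f|)'(x)\geq2/x$ for all $x\geq x_0$. Hence $|f(x)|/x\to\infty$. The same argument applies on the negative axis.

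So there is $M>0$ such that, on each of the two half-lines of $\R\setminus[-M,M]$, either $|f|\leq M$ throughout or $|f(x)|\geq2|x|$ throughout. A half-line of the second kind is mapped into one of the two half-lines.

Suppose that three consecutive points of an orbit lie outside $[-M,M]$. Then the half-lines containing the first two are of the second kind. Whether or not they coincide, their union is forward invariant, and the orbit tends to infinity. If no three consecutive points lie outside $[-M,M]$, the orbit is bounded by the continuity of $f$.
\end{proof}

\end{document}
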